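\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\def\R{\mathbb{R}}
\def\S{\mathbb{S}}
\def\H{\mathcal{H}}
\def\step#1#2{\par\smallskip\noindent{\underline{\it Step~#1.}}\emph{ #2}\\}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{op}[theorem]{Open Problem}

\title[Isoperimetric problem with Cauchy density]{Isoperimetric regions in $\R^n$ with Cauchy density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find all isoperimetric regions in $\R^n$ with density $(1+|x|^2)^{-\beta}$, for every dimension, exponent and volume. They are bounded by hyperplanes or round spheres, not always centered at the origin. We also solve the problem for the density $(1-|x|^2)^p$, $p>0$, on the unit ball.
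\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

For a radial density on $\R^n$, weighting both volume and perimeter, the existence of isoperimetric regions is now well understood. Morgan and Pratelli~\cite{MP} proved it when the density diverges and conjectured it whenever the density increases. Their conjecture was proved by De Philippis, Franzina and Pratelli~\cite{DFP}. Much less is known about what the regions are. We answer this question for the Cauchy (or multivariate Student) measures, the standard heavy-tailed counterparts of the Gauss measure.

Let $B(r)$ be the ball of radius $r$ about the origin, and let $\Omega_a$ be the ball with center $a\in\R^n$ and radius $\sqrt{1+|a|^2}$. Call a half-space \emph{central} if its boundary contains the origin. Complementary sets have equal perimeter, so it is enough to consider sets of measure at least $1/2$.

\par\medskip\noindent
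{\bf Theorem~\ref{cauchy}.} {\it Let $\mu$ be the probability measure on $\R^n$ with density proportional to $(1+|x|^2)^{-\beta}$, $\beta>n/2$. The isoperimetric sets of measure $t\in[1/2,1)$ are exactly the following.
\begin{enumerate}
\item If $\beta<n$: the ball about the origin, and also its complement when $t=1/2$.
\item If $\beta=n$: the ball about the origin when $t>1/2$; all the balls $\Omega_a$, their complements and the central half-spaces when $t=1/2$.
\item If $\beta>n$: the ball about the origin when $t\geq\mu(B(1))$; the balls $\Omega_a$, for a unique value of $|a|$, when $1/2<t<\mu(B(1))$; the central half-spaces when $t=1/2$.
\end{enumerate}}
\medskip

Thus a hyperplane is a best bisector precisely when the number $2\beta-n$ of degrees of freedom is at least the dimension. Corollary~\ref{conc} deduces a sharp concentration inequality.

Theorem~\ref{growing} treats the increasing densities $(1+|x|^2)^p$, $p>0$. Here the regions are centered up to radius $1$, and then they move off center. They always contain the origin, a property asked about in~\cite[Open Problem~8.3]{MP}. For the exponents in between there are no isoperimetric sets (Remark~\ref{nonex}). Theorem~\ref{ball} treats the density $(1-|x|^2)^p$ on the unit ball. Remark~\ref{why} explains what singles out these densities.

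Complete solutions for radial densities are scarce. The main ones are half-spaces for the Gauss density~\cite{Bor,ST}; balls about the origin for log-convex densities, by Chambers~\cite{C} (see also~\cite{RCBM}); balls with the origin on their boundary for $|x|^p$, $p>0$, by Dahlberg et al.~\cite{DDNT} in the plane and Boyer et al.~\cite{BBCLT} in general; and exteriors of balls for $|x|^{-p}$, $p>n$~\cite{DHHT}. For piecewise constant densities see~\cite{CMV}. The Gauss density and $|x|^p$ are scaling limits of the densities studied here.

For Cauchy measures on the line the problem was solved by Bobkov and Houdr\'e~\cite{BH}; see also~\cite{FPR}. In higher dimensions, lower bounds for the perimeter are due to Bobkov~\cite{Bo}, Bobkov and Ledoux~\cite{BL}, Cattiaux et al.~\cite{CGGR} and Milman~\cite{Mi}. We know of no earlier determination of the minimizers for $n\geq2$, although the exponent $\beta=n-1$ reduces quickly to the isoperimetric inequality on the sphere.

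{\bf The proofs.} As in~\cite{C,BBCLT}, we symmetrize and study a generating curve, comparing it with tangent circles centered on the axis. The main new step is Lemma~\ref{ode}. We consider the difference of the two principal curvatures, together with the mean curvature for the metric of constant curvature whose totally geodesic hypersurfaces are the $\partial\Omega_a$. These two quantities solve a \emph{linear} system along the curve. For $\beta<0$ or $\beta>n-1$ the system is cooperative in the direction in which the density decreases, and this forces the curve to be a circle or a line.

For $n/2<\beta\leq n-1$ the system is not of this kind. There we construct a radial map onto a round sphere which does not increase area. This type of comparison goes back to Bray and Morgan~\cite{BM}.

Section~\ref{sectround} compares round candidates with each other. Sections~\ref{sectgeom} and~\ref{sectslow} treat the two ranges of exponents. Section~\ref{sectmain} proves the main results, and Section~\ref{sectopen} lists open problems. Throughout, $n\geq2$.

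\section{Preliminaries}

All our densities have the form
\[
f=|\varrho|^{-\beta}\,,\qquad \varrho(x)=k+|x|^2\,,
\]
on an open set $U$, in one of three cases:
\begin{itemize}
\item[(C)] $k=1$, $U=\R^n$, $\beta>n/2$ (Cauchy densities);
\item[(P)] $k=1$, $U=\R^n$, $\beta<0$ (polynomial growth);
\item[(B)] $k=-1$, $U=B(1)$, $\beta<0$ (densities on the ball).
\end{itemize}
We write $r=|x|$ and $S(r)=\partial B(r)$. For $a\in\R^n$ we put
\[
\Omega_a:=\big\{x\in U:\ |x|^2-k<2\,a\cdot x\big\}\,.
\]
This is the part in $U$ of the ball with center $a$ and radius $\sqrt{k+|a|^2}$. For $k=1$ it agrees with the notation of the introduction. For $k=-1$ it is nonempty when $|a|>1$, and the ball is then orthogonal to $S(1)$.

A set $E\subseteq U$ of locally finite perimeter, with reduced boundary $\partial^*E$, has volume and perimeter
\[
|E|_f:=\int_E f\,dx\,,\qquad P_f(E):=\int_{U\cap\partial^*E}f\,d\H^{n-1}\,.
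\]
It is \emph{isoperimetric} if $0<|E|_f<|U|_f$ and no set of the same volume has smaller perimeter. Sets which differ by a null set are identified.

Consider a hypersurface with unit normal $\nu$. Let $H_0$ be the sum of its principal curvatures, positive for a sphere with the outward normal. The \emph{generalized mean curvature} is $H_f=H_0+\partial_\nu\log f$. For our densities,
\begin{equation}\label{Hf}
H_f=H_0-\beta\eta\,,\qquad\hbox{where}\quad\eta:=\frac{2\,x\cdot\nu}{\varrho}\,.
\end{equation}
If the boundary of a set moves with outward normal speed $u$, its volume and perimeter change at the rates $\int uf\,d\H^{n-1}$ and $\int H_f\,uf\,d\H^{n-1}$; see~\cite{RCBM}.

We use two known results.

\begin{theorem}[{\bf Existence and regularity}]\label{reg}
In each of the three cases, isoperimetric sets exist for all volumes between $0$ and $|U|_f$. In case~{\rm(P)} they are bounded. The boundary in $U$ of an isoperimetric set is a smooth hypersurface with constant $H_f$, apart from a closed singular set of Hausdorff dimension at most $n-8$. The tangent cones minimize perimeter, and a point at which one of them is a half-space is regular.
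\end{theorem}

In cases (C) and (B) the total volume is finite. A minimizing sequence therefore loses no volume, and existence follows by compactness and lower semicontinuity. Case (P) is covered by~\cite[Theorems~3.3 and~5.9]{MP}. For regularity see~\cite{Mo} and~\cite[Part~III]{Ma}.

The \emph{spherical symmetrization} $E^*$ of $E$ meets each sphere $S(r)$ in the cap centered at $re_1$ with the same area as $E\cap S(r)$.

\begin{theorem}[{\bf Symmetrization}]\label{sym}
One has $|E^*|_f=|E|_f$ and $P_f(E^*)\leq P_f(E)$. Suppose that the two perimeters are finite and equal. Suppose also that the radii for which the cap is neither empty nor full form an open interval, on which its opening angle is smooth. Then $E$ is a rotation of $E^*$.
\end{theorem}

Cagnetti, Perugini and St\"oger~\cite[Theorems~1.1 and~1.2]{CPS} prove the Euclidean inequality over every Borel set of radii, and the Euclidean rigidity statement. Since $f$ is radial and positive, the weighted inequality follows, and weighted equality implies Euclidean equality in each ball $B(r)$. Their rigidity theorem then applies to $E\cap B(r)$ for almost every $r$. Compare~\cite[Theorem~6.2]{MP}.

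\section{Round spheres\label{sectround}}

On the sphere with center $a$ and radius $R$, the outward normal satisfies $2R\,x\cdot\nu=r^2+R^2-|a|^2$. Hence
\begin{equation}\label{sphere}
\eta=\frac1R+\frac{R^2-|a|^2-k}{R\varrho}\,,\qquad
H_f=\frac{n-1-\beta}{R}-\beta\,\frac{R^2-|a|^2-k}{R\varrho}\,.
\end{equation}
In particular, $\partial\Omega_a$ has constant generalized mean curvature.

\begin{remark}\label{why}{\rm
For an arbitrary radial density $e^{v(r)}$, the same sphere has
\[
H_f=\frac{n-1}R+v'(r)\,\frac{r^2+R^2-|a|^2}{2Rr}\,.
\]
If $a\neq0$ and this is constant on an open piece of the sphere, then on the corresponding radii the density is a constant times a power of $\big|r^2+R^2-|a|^2\big|$. Up to scaling, therefore, only the densities $|k+r^2|^{-\beta}$ with $k\in\{-1,0,1\}$ can have off-center round solutions.}
\end{remark}

We first slide a ball away from the origin, keeping its volume fixed.

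\begin{lemma}\label{slide}
Let $B_s$, $s\geq0$, be balls of equal volume with center $se_1$ and radius $R(s)$, compactly contained in $U$. For $s>0$, the derivative of $P_f(B_s)$ has the sign of $\beta\big(R(s)^2-s^2-k\big)$, and vanishes when this number does.
\end{lemma}
\begin{proof}
The function $R$ is smooth by the implicit function theorem. The normal speed is $u=R'+\nu_1$, and $\int_{\partial B_s}uf=0$. By~(\ref{sphere}),
\[
\frac{d}{ds}P_f(B_s)=-\frac\beta R\,\big(R^2-s^2-k\big)\int_{\partial B_s}\frac{uf}{\varrho}\,d\H^{n-1}\,.
\]
On $\partial B_s$ we have $\varrho=k+s^2+R^2+2sR\nu_1$, which does not vanish. So $1/\varrho$ is a strictly decreasing function of $\nu_1$, while $u$ is strictly increasing in $\nu_1$ and has weighted mean zero. The integral is therefore negative.
\end{proof}

\begin{lemma}\label{vol}
If $k=1$, then $|\Omega_a|_f$ is a continuous function of $|a|$, which is strictly increasing for $\beta<n$, constant for $\beta=n$, and strictly decreasing for $\beta>n$. In case~{\rm(B)} it is continuous and strictly increasing for $|a|\geq1$. In cases~{\rm(C)} and~{\rm(B)} it tends to $|U|_f/2$ as $|a|\to\infty$.
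\end{lemma}
\begin{proof}
Let $k=1$ and $a\neq0$. The fraction $q(r)$ of $S(r)$ which lies in $\Omega_a$ is the fraction of $\S^{n-1}$ on which $\theta_1>(r^2-1)/(2|a|r)$. Thus $q(1/r)=1-q(r)$. Substituting $1/r$ for $r$ in the part of the integral inside $B(1)$, we find
\[
|\Omega_a|_f=|B(1)|_f+\H^{n-1}(\S^{n-1})\int_1^\infty q(r)\,r^{n-1}f(r)\,\big(1-r^{2(\beta-n)}\big)\,dr\,.
\]
For $r>1$ the number $q(r)$ increases with $|a|$, strictly once it is positive. This gives the first claim.

In case (B), the sets $\Omega_{se_1}$ increase strictly with $s\geq1$. In all cases they converge to $U\cap\{x_1>0\}$ as $s\to\infty$, which gives the last claim.
\end{proof}

\begin{prop}\label{compare}
Consider case~{\rm(C)}. If $\beta=n$, all the balls $\Omega_a$ and all central half-spaces have the same volume and the same perimeter. If $\beta<n$, then each $\Omega_a$ with $a\neq0$, and each central half-space, has larger perimeter than the ball about the origin of the same volume.
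\end{prop}
\begin{proof}
Let $B_s$ be the ball with center $se_1$ and half of the total volume. As $s\to\infty$, the volume condition forces $R(s)-s\to0$. Hence $\partial B_s$ converges smoothly on compact sets to the boundary of $\Pi=\{x_1>0\}$. The area of any sphere inside $B(r)$ is at most $Cr^{n-1}$, so the weighted area of $\partial B_s$ outside $B(L)$ is at most $CL^{n-1-2\beta}$. Since $2\beta>n-1$, we get $P_f(B_s)\to P_f(\Pi)$.

If $\beta=n$, then $B_s=\Omega_{se_1}$ by Lemma~\ref{vol}, and $P_f(B_s)$ is constant by Lemma~\ref{slide}.

If $\beta<n$, every $\Omega_a$ has less than half of the volume, so $R(s)^2>1+s^2$ for all $s$. By Lemma~\ref{slide}, $P_f(B_s)$ is strictly increasing, and so $P_f(\Pi)>P_f(B_0)$. Now fix $a\neq0$ and take instead the balls $B_s$ of volume $|\Omega_a|_f$. By Lemma~\ref{vol}, $R(s)^2>1+s^2$ for $s<|a|$. Therefore $P_f(\Omega_a)=P_f(B_{|a|})>P_f(B_0)$.
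\end{proof}

\section{Roundness of isoperimetric sets\label{sectgeom}}

In this section we assume that
\begin{equation}\label{range}
\beta<0\quad\hbox{or}\quad\beta>n-1\,.
\end{equation}
Equivalently, $\beta$ and $m:=\beta-n+1$ are nonzero and have the same sign. Our goal is the following result.

\begin{prop}[{\bf Roundness}]\label{round}
Assume~(\ref{range}), and let $E$ be an isoperimetric set. Then $E$ or $U\setminus E$ is a ball $B(r)$ with $\beta(r^2-k)\geq0$, or one of the sets $\Omega_a$, or the part in $U$ of a central half-space.
\end{prop}

The proof rests on a lemma about hypersurfaces of revolution. Let $\Sigma$ be a smooth embedded hypersurface, closed as a subset of $U$ and invariant under all orthogonal maps fixing the $x_1$-axis. We suppose that it meets the axis only orthogonally. A \emph{generating curve} of $\Sigma$ is a connected component of its intersection with the half-plane $\{(x_1,y,0,\dots,0):y>0\}$.

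\begin{lemma}\label{ode}
Assume~(\ref{range}), and let $\Sigma$ have constant generalized mean curvature. Let $\Gamma$ be a generating curve which starts at a point of the axis and along which $f$ is non-increasing. Then $\Gamma$ lies on a sphere about the origin, or on $\partial\Omega_a$ for some $a$ on the axis, or on the hyperplane $\{x_1=0\}$.
\end{lemma}
\begin{proof}
Parametrize $\Gamma$ by arclength $s$, starting from the axis. Let $\kappa_1$ be its curvature, so that $\nu'=\kappa_1x'$, and let $\kappa_2=\nu_y/y$. Then $H_0=\kappa_1+(n-2)\kappa_2$. Call $\lambda$ the constant value of $H_f$. We divide the proof into three steps.

\step{I}{A linear system.}
Define
\[
D:=\kappa_1-\kappa_2\,,\qquad G:=H_0-(n-1)\eta\,,\qquad \Theta:=\kappa_1-\eta\,,\qquad\sigma:=\frac{\varrho'}\varrho\,.
\]
These functions extend continuously to any endpoint of $\Gamma$ on the axis, and $D=0$ there. From the definitions,
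\begin{equation}\label{theta}
(n-1)\,\Theta=G+(n-2)D\,.
\end{equation}
Since $\nu_y'=\kappa_1y'$ and $(x\cdot\nu)'=\kappa_1\varrho'/2$, we have
\begin{equation}\label{der}
\kappa_2'=\frac{y'}y\,D\,,\qquad\eta'=\sigma\Theta\,.
\end{equation}
By~(\ref{Hf}), the equation $H_f=\lambda$ can be written in either of the forms
\begin{equation}\label{two}
G=\lambda+m\eta\,,\qquad D+(n-1)\kappa_2=\lambda+\beta\eta\,.
\end{equation}
Differentiating both and using~(\ref{der}), we obtain
\begin{equation}\label{system}
G'=m\sigma\,\Theta\,,\qquad\big(y^{n-1}D\big)'=\beta\sigma\,y^{n-1}\Theta\,.
\end{equation}
The hypothesis that $f$ is non-increasing says that $\beta\sigma\geq0$. By~(\ref{range}), also $m\sigma\geq0$.

\step{II}{The case $G(0)=0$.}
For small $s$ the function $y$ is increasing. Integrating~(\ref{system}), we then get
\[
|G(s)|+|D(s)|\leq C\int_0^s|\Theta|\,.
\]
By~(\ref{theta}) and Gronwall's lemma, $G=D=0$ for small $s$. The linear system~(\ref{theta}), (\ref{system}) is regular where $y>0$, so $G=D=0$ on all of $\Gamma$. Hence $\kappa_1=\kappa_2=\eta$, and by~(\ref{der}) this common value is a constant $c$.

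If $c=0$, then $\nu_y=0$ and $x\cdot\nu=0$, so $\Gamma$ lies on $\{x_1=0\}$. If $c\neq0$, then $a=x-\nu/c$ is a fixed point of the axis, and $\Gamma$ lies on the sphere with center $a$ and radius $R=1/|c|$. For the outward normal of this sphere we have $\eta=1/R$. By~(\ref{sphere}), this means $R^2=k+|a|^2$.

\step{III}{The case $G(0)\neq0$.}
After reversing $\nu$ if necessary, we have $G(0)>0$, and so $\Theta(0)>0$. As long as $\Theta>0$, both $G$ and $y^{n-1}D$ are non-decreasing by~(\ref{system}). In particular $D\geq0$, and~(\ref{theta}) gives
\begin{equation}\label{lower}
(n-1)\,\Theta\geq G\geq G(0)\,.
\end{equation}
So $\Theta$ never vanishes, and these facts hold on all of $\Gamma$.

Recall that $r$ is monotone along $\Gamma$. Suppose first that $\Gamma$ stays in a compact subset of $U$, as it always does in case (P). Then it ends on the axis. The non-decreasing function $y^{n-1}D$ vanishes at both ends, and hence identically. By~(\ref{system}) we get $\sigma\equiv0$, that is, $\Gamma$ lies on a sphere about the origin.

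Otherwise, either $\varrho\to\infty$ in case (C), or $\varrho\to0$ in case (B). By~(\ref{system}) and~(\ref{lower}) we have $G'\geq m\sigma G/(n-1)$, and therefore
\begin{equation}\label{growth}
G\geq c_0\,|\varrho|^{\frac m{n-1}}
\end{equation}
for some $c_0>0$. On the other hand $G=\lambda+m\eta$ by~(\ref{two}). In case (C) we have $|\eta|\leq1$, so $G$ is bounded; this contradicts~(\ref{growth}) because $m>0$. In case (B) we have $|\eta|\leq2/|\varrho|$, so $G\leq C/|\varrho|$; this contradicts~(\ref{growth}) because $m/(n-1)<-1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{round}]
By Theorem~\ref{sym}, the set $F=E^*$ is also isoperimetric. Let $\Sigma$ be its boundary in $U$.

\step{I}{$\Sigma$ is smooth.}
By Theorem~\ref{reg} we may assume $n\geq8$. The singular set is invariant under the rotations about the axis. Their orbits off the axis have dimension $n-2$, so the singular set lies on the axis. A tangent cone at a point of the axis has the same invariance. Its boundary is thus made of cones over parallels of $\S^{n-1}$, and only the cone over the equator is minimal. So the tangent cone is a half-space and the point is regular.

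In every dimension, the symmetry of $F$ now shows that $\Sigma$ meets the axis only orthogonally.

\step{II}{Each component of $\Sigma$ is round.}
The slices of $F$ are caps centered on the positive axis, so the outer normal satisfies $x_1\nu_y-y\nu_1\geq0$ in the half-plane $y>0$. For one of the two orientations of a generating curve, this quantity equals $rr'$. Hence $r$ is monotone along each generating curve $\Gamma$. In particular $\Gamma$ is not a closed loop, since it would then lie on a half-circle.

Towards the end at which $r$ is smallest, $\Gamma$ stays in a compact subset of $U$, and so it reaches the axis. In case (P) the same holds at the other end, because $F$ is bounded. In all cases, then, $\Gamma$ starts on the axis at the end where $f$ is largest. By Lemma~\ref{ode}, each component of $\Sigma$ is a sphere $S(r)$, or $U\cap\partial\Omega_a$, or $U\cap\{x_1=0\}$.

A component $S(r)$ must satisfy $\beta(r^2-k)\geq0$. Indeed, otherwise Lemma~\ref{slide} shows that moving it slightly off center, with the same enclosed volume, decreases the perimeter of $F$.

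\step{III}{$\Sigma$ has only one component.}
In case (B) the inequality $\beta(r^2-k)\geq0$ never holds, so every component crosses $S(r)$ transversally for all $r$ close to $1$. Since the slices of $F$ are caps, there is only one component.

Now let $k=1$. The hyperplane $\{x_1=0\}$ meets all the other candidates, so if it is a component it is the only one. Otherwise the components are disjoint spheres enclosing the origin, and so they are nested. Consider their generalized mean curvatures with respect to their own outward normals. In case (P) these are all positive, because $H_0>0$ and $\eta>0$. In case (C) they are all negative, since by~(\ref{sphere}) and Step~II
\begin{equation}\label{negative}
H_f\leq\frac{n-1-\beta}R<0\,.
\end{equation}
If there were more than one component, we could choose two consecutive ones, because $\Sigma$ is locally finite. The outer normal of $F$ points outward on one of them and inward on the other. So $H_f$ would take both signs on $\partial F$, against Theorem~\ref{reg}.

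\step{IV}{Conclusion.}
We have shown that $F$ is one of the sets in the statement. If $\Sigma$ is a sphere about the origin, then every slice of $F$ is empty or full, and so $E=F$. In the other cases $E$ is a rotation of $F$ by Theorem~\ref{sym}.
\end{proof}

\section{Slowly decaying densities\label{sectslow}}

We turn to the Cauchy densities not covered by~(\ref{range}). For these the argument is direct, and it needs neither regularity nor symmetrization.

\begin{prop}\label{slow}
Consider case~{\rm(C)} with $\beta\leq n-1$. Let $E$ be a set with $|E|_f\geq|\R^n|_f/2$, and let $B$ be the ball about the origin with the same volume. Then $P_f(E)\geq P_f(B)$. Equality holds only if $E=B$, or if the volume is half of the total and $E=\R^n\setminus B$.
\end{prop}
\begin{proof}
Let $b=\beta/(n-1)$, so that $1/2<b\leq1$, and put
\[
\varphi(r)=r\,(1+r^2)^{-b}\,.
\]
The function $\varphi$ tends to $0$ at $0$ and at infinity. Its only critical point is a nondegenerate maximum at $r_*=(2b-1)^{-1/2}$; call $\Phi=\varphi(r_*)$. Define an increasing bijection $\vartheta:(0,\infty)\to(0,\pi)$ by $\Phi\sin\vartheta=\varphi$. It is of class ${\rm C}^1$ with positive derivative, and for $r\neq r_*$
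\begin{equation}\label{vartheta}
(\vartheta')^2=\frac{(\varphi')^2}{\Phi^2-\varphi^2}\,.
\end{equation}
Let $M$ be the round $n$-sphere of radius $\Phi$. Let $T:\R^n\setminus\{0\}\to M$ send $r\theta$ to the point with polar angle $\vartheta(r)$ and direction $\theta\in\S^{n-1}$. The pull-back of the metric of $M$ is
\begin{equation}\label{pull}
\Phi^2(\vartheta')^2\,dr^2+\varphi^2g_{\S^{n-1}}\,.
\end{equation}
Since $\varphi^{n-1}=r^{n-1}f$, the pull-back of its volume is $\Phi\,\vartheta'f\,dx$.

\step{I}{$T$ does not increase perimeter.}
The weighted area is the area for the metric $(\varphi/r)^2dr^2+\varphi^2g_{\S^{n-1}}$. We claim that this metric dominates~(\ref{pull}), that is, $\Phi\vartheta'\leq\varphi/r$. With $z=r^2/(1+r^2)$ we have
\[
\frac{r\varphi'}\varphi=1-2bz\,,\qquad\varphi^2=z(1-z)^{2b-1}\,.
\]
By~(\ref{vartheta}), the claim is thus equivalent to
\begin{equation}\label{claim}
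\frac{(1-z)^{2b-1}}{1-bz}\leq4b\,\Phi^2\,.
\end{equation}
Equality holds at $z=1/(2b)$, which corresponds to $r_*$. The logarithmic derivative of the left side is
\[
\frac{(1-b)(1-2bz)}{(1-z)(1-bz)}\,,
\]
so the left side is largest at that point. This proves~(\ref{claim}).

The two poles of $M$ carry no perimeter. Hence the perimeter of $T(E)$ in $M$ is at most $P_f(E)$. By~(\ref{pull}), equality holds for balls about the origin.

\step{II}{$\vartheta'$ is strictly decreasing.}
Set
\[
K:=-\frac{\varphi''}\varphi=\frac{2b\,\big(3-(2b-1)r^2\big)}{(1+r^2)^2}\,.
\]
The function $K$ is positive and strictly decreasing on $(0,\sqrt3\,r_*)$, and nonpositive from there on. The numerator and the denominator in~(\ref{vartheta}) vanish at $r_*$, and their derivatives are $-2K\varphi\varphi'$ and $-2\varphi\varphi'$. So $(\vartheta')^2$ is the average of $K$ between $r_*$ and $r$, with weight $|\varphi\varphi'|$.

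It follows that $(\vartheta')^2<K$ for $r<r_*$. It also follows that $(\vartheta')^2>K$ for $r>r_*$, this being obvious where $K\leq0$. Differentiating~(\ref{vartheta}), we conclude that
\[
\big((\vartheta')^2\big)'=\frac{2\varphi\varphi'}{\Phi^2-\varphi^2}\,\big((\vartheta')^2-K\big)<0\qquad\hbox{for }r\neq r_*\,.
\]

\step{III}{Conclusion.}
By Step~II, among all sets of given weighted volume, the exterior of a ball about the origin is the only one whose image in $M$ has least volume. Let $C=\R^n\setminus B$, and let $C'$ be the exterior of a ball about the origin with $|C'|_f=|E|_f$. Then $C'\supseteq C$, and
\[
{\rm vol}\,T(\R^n\setminus E)\geq{\rm vol}\,T(C)\,,\qquad
{\rm vol}\,T(E)\geq{\rm vol}\,T(C')\geq{\rm vol}\,T(C)\,.
\]
So both $T(E)$ and its complement have at least the volume of the cap $T(C)$, which is therefore at most a hemisphere. By the isoperimetric inequality on the sphere~\cite{BZ}, the perimeter of $T(E)$ is at least that of $T(C)$. By Step~I, $P_f(E)\geq P_f(B)$.

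The area of the boundary of a cap increases strictly with its volume up to a hemisphere. Hence equality requires that $T(\R^n\setminus E)$ or $T(E)$ has exactly the volume of $T(C)$. In the first case $E=B$, and in the second $E=C'=C$.
\end{proof}

\section{The main results\label{sectmain}}

We begin with the Cauchy measures.

\begin{theorem}[{\bf Cauchy densities}]\label{cauchy}
Let $\mu$ be the probability measure on $\R^n$ with density proportional to $(1+|x|^2)^{-\beta}$, $\beta>n/2$. The isoperimetric sets of measure $t\in[1/2,1)$ are exactly the following.
\begin{enumerate}
\item If $\beta<n$: the ball about the origin, and also its complement when $t=1/2$.
\item If $\beta=n$: the ball about the origin when $t>1/2$; all the balls $\Omega_a$, their complements and the central half-spaces when $t=1/2$.
\item If $\beta>n$: the ball about the origin when $t\geq\mu(B(1))$; the balls $\Omega_a$, for a unique value of $|a|$, when $1/2<t<\mu(B(1))$; the central half-spaces when $t=1/2$.
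\end{enumerate}
\end{theorem}
\begin{proof}
For $\beta\leq n-1$ this is Proposition~\ref{slow}, so let $\beta>n-1$. Isoperimetric sets exist by Theorem~\ref{reg}. By Proposition~\ref{round} they are found among the balls $B(r)$ with $r\geq1$, the balls $\Omega_a$, the central half-spaces, and the complements of these sets.

Let $\beta>n$. By Lemma~\ref{vol}, $\mu(\Omega_a)$ decreases strictly from $\mu(B(1))$ to $1/2$ as $|a|$ grows. So for each $t\geq1/2$ there is exactly one candidate up to rotations, namely the one in~(3).

Let $\beta=n$. Then $\mu(\Omega_a)=1/2$ for all $a$, and for $t>1/2$ the only candidate is the ball about the origin. For $t=1/2$ all the candidates have the same perimeter by Proposition~\ref{compare}, so all of them are isoperimetric.

Finally let $n-1<\beta<n$, so that $\mu(B(1))\leq\mu(\Omega_a)<1/2$. Choose $r$ with $\mu(B(r))=t$; then $r>1$. By Proposition~\ref{compare}, neither a central half-space nor any $\Omega_a$ with $a\neq0$ is isoperimetric, and the same then holds for their complements. Apart from $B(r)$, the only possible candidate left is $\R^n\setminus B(r')$, with $r'\geq1$ and $\mu(B(r'))=1-t$. Here $r'\leq r$. By~(\ref{negative}), the perimeter of a ball about the origin decreases strictly with the radius on $[1,\infty)$. So this candidate has larger perimeter than $B(r)$ unless $r'=r$, that is, unless $t=1/2$.
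\end{proof}

A neighborhood of a ball about the origin is again such a ball, so the theorem can be integrated in the usual way (cf.~\cite{BH}).

\begin{corollary}[{\bf Sharp concentration}]\label{conc}
Let $\mu$ be as in Theorem~\ref{cauchy}, and let $A$ be a Borel set with $\mu(A)=\mu(B(r))\geq1/2$. If $\beta>n$, assume also that $r\geq1$. Then the $s$-neighborhood $A_s$ of $A$ satisfies
\[
\mu(A_s)\geq\mu\big(B(r+s)\big)\qquad\hbox{for every }s>0\,.
\]
\end{corollary}
\begin{proof}
As long as $\mu(A_s)<1$, define $\rho(s)\geq r$ by $\mu(B(\rho(s)))=\mu(A_s)$. The ball $B(\rho(s))$ is isoperimetric by Theorem~\ref{cauchy}. By the coarea formula, $\rho$ is locally absolutely continuous for $s>0$, and for almost every $s$
\[
P_f\big(B(\rho)\big)\,\rho'\geq P_f(A_s)\geq P_f\big(B(\rho)\big)\,.
\]
Hence $\rho(s)\geq r+s$.
\end{proof}

Next we consider the increasing densities.

\begin{theorem}[{\bf Polynomial growth}]\label{growing}
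Consider $\R^n$ with density $f=(1+|x|^2)^p$, $p>0$. For volumes $V\leq|B(1)|_f$, the only isoperimetric set is the ball about the origin. For $V>|B(1)|_f$, the isoperimetric sets are the balls $\Omega_a$, where $|a|>0$ is uniquely determined by $V$.
\end{theorem}
\begin{proof}
Here $\beta=-p$. The sets of finite volume listed in Proposition~\ref{round} are the balls $B(r)$ with $r\leq1$ and the balls $\Omega_a$. By Lemma~\ref{vol}, two of them with the same volume differ by a rotation. Since isoperimetric sets exist, the claim follows.
\end{proof}

\begin{remark}\label{nonex}{\rm
For the remaining exponents $0<\beta\leq n/2$, the density $(1+|x|^2)^{-\beta}$ admits no isoperimetric sets; compare~\cite[Proposition~3.2]{MP}. Indeed, $f$ tends to $0$ and every half-space has infinite volume. Take a ball $B$ of fixed volume $V$, with radius $R$ and center $x_0\to\infty$. Then $R\to\infty$, and $B$ leaves every compact set. The divergence theorem for the field $f(x)(x-x_0)/R$ gives
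\[
P_f(B)\leq\frac{nV}R+\int_B|\nabla f|\leq V\Big(\frac nR+\sup_B\frac{2\beta}{|x|}\Big)\longrightarrow0\,.
\]
Together with Theorems~\ref{cauchy} and~\ref{growing} and the Euclidean case $\beta=0$, this accounts for every real exponent.}
\end{remark}

Our last theorem extends the classical solution for the ball with constant density (see~\cite{BZ}).

\begin{theorem}[{\bf Densities on the ball}]\label{ball}
Consider $B(1)$ with density $(1-|x|^2)^p$, $p>0$. The isoperimetric sets are exactly the intersections of $B(1)$ with balls orthogonal to $S(1)$, their complements in $B(1)$, and the half-balls.
\end{theorem}
\begin{proof}
In case (B), no ball $B(r)$ satisfies $\beta(r^2-k)\geq0$. So Proposition~\ref{round} leaves only the sets in the statement. By Lemma~\ref{vol}, two of them with the same volume differ by a rotation. Since isoperimetric sets exist for all volumes, all these sets are isoperimetric.
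\end{proof}

\section{Open problems\label{sectopen}}

We close with some questions suggested by the proofs.

\begin{op}
For the densities of Section~\ref{sectgeom}, is every compact, connected, embedded hypersurface of constant generalized mean curvature a round sphere? Lemma~\ref{ode} needs both axial symmetry and monotonicity of the density along the generating curve. For an Alexandrov-type theorem with the density $e^{|x|^2/4}$, see~\cite{BX}.
\end{op}

\begin{op}
What are the isoperimetric sets for the other densities of Remark~\ref{why}, such as $(1-|x|^2)^{-\beta}$ on the ball with $0<\beta<1$? Here $\beta$ and $m$ have opposite signs.
\end{op}

\begin{op}
Let $e^{v(r)}$ be an increasing density for which $rv'(r)$ is strictly increasing. Does every isoperimetric set contain the origin? This holds in Theorem~\ref{growing}, while for $|x|^p$, where $rv'$ is constant, the origin lies on the boundary.
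\end{op}

\begin{op}
Are optimal double bubbles for a Cauchy density with $\beta>n$ made of pieces of round spheres and hyperplanes?
\end{op}

\begin{thebibliography}{99}

\bibitem{BX} J. Bai, C. Xia, \emph{An Alexandrov-type theorem in warped product manifolds with radial density}, arXiv:2608.08548.

\bibitem{Bo} S. G. Bobkov, \emph{Large deviations and isoperimetry over convex probability measures with heavy tails}, Electron. J. Probab. {\bf 12} (2007), 1072--1100.

\bibitem{BH} S. G. Bobkov, C. Houdr\'e, \emph{Some connections between isoperimetric and Sobolev-type inequalities}, Mem. Amer. Math. Soc. {\bf 129} (1997), no.~616.

\bibitem{BL} S. G. Bobkov, M. Ledoux, \emph{Weighted Poincar\'e-type inequalities for Cauchy and other convex measures}, Ann. Probab. {\bf 37} (2009), 403--427.

\bibitem{Bor} C. Borell, \emph{The Brunn--Minkowski inequality in Gauss space}, Invent. Math. {\bf 30} (1975), 207--216.

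\bibitem{BBCLT} W. Boyer, B. Brown, G. R. Chambers, A. Loving, S. Tammen, \emph{Isoperimetric regions in $\R^n$ with density $r^p$}, Anal. Geom. Metr. Spaces {\bf 4} (2016), 236--265.

\bibitem{BM} H. Bray, F. Morgan, \emph{An isoperimetric comparison theorem for Schwarzschild space and other manifolds}, Proc. Amer. Math. Soc. {\bf 130} (2002), 1467--1472.

\bibitem{BZ} Yu. D. Burago, V. A. Zalgaller, \emph{Geometric Inequalities}, Springer, 1988.

\bibitem{CPS} F. Cagnetti, M. Perugini, D. St\"oger, \emph{Rigidity for perimeter inequality under spherical symmetrisation}, Calc. Var. Partial Differential Equations {\bf 59} (2020), Paper No.~139.

\bibitem{CMV} A. Ca\~nete, M. Miranda Jr., D. Vittone, \emph{Some isoperimetric problems in planes with density}, J. Geom. Anal. {\bf 20} (2010), 243--290.

\bibitem{CGGR} P. Cattiaux, N. Gozlan, A. Guillin, C. Roberto, \emph{Functional inequalities for heavy tailed distributions and application to isoperimetry}, Electron. J. Probab. {\bf 15} (2010), 346--385.

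\bibitem{C} G. R. Chambers, \emph{Proof of the log-convex density conjecture}, J. Eur. Math. Soc. {\bf 21} (2019), 2301--2332.

\bibitem{DDNT} J. Dahlberg, A. Dubbs, E. Newkirk, H. Tran, \emph{Isoperimetric regions in the plane with density $r^p$}, New York J. Math. {\bf 16} (2010), 31--51.

\bibitem{DFP} G. De Philippis, G. Franzina, A. Pratelli, \emph{Existence of isoperimetric sets with densities ``converging from below'' on $\R^N$}, J. Geom. Anal. {\bf 27} (2017), 1086--1105.

\bibitem{DHHT} A. D\'\i az, N. Harman, S. Howe, D. Thompson, \emph{Isoperimetric problems in sectors with density}, Adv. Geom. {\bf 12} (2012), 589--619.

\bibitem{FPR} F. Feo, M. R. Posteraro, C. Roberto, \emph{Quantitative isoperimetric inequalities for log-convex probability measures on the line}, J. Math. Anal. Appl. {\bf 420} (2014), 879--907.

\bibitem{Ma} F. Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, 2012.

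\bibitem{Mi} E. Milman, \emph{Beyond traditional curvature-dimension I: new model spaces for isoperimetric and concentration inequalities in negative dimension}, Trans. Amer. Math. Soc. {\bf 369} (2017), 3605--3637.

\bibitem{Mo} F. Morgan, \emph{Regularity of isoperimetric hypersurfaces in Riemannian manifolds}, Trans. Amer. Math. Soc. {\bf 355} (2003), 5041--5052.

\bibitem{MP} F. Morgan, A. Pratelli, \emph{Existence of isoperimetric regions in $\R^n$ with density}, Ann. Global Anal. Geom. {\bf 43} (2013), 331--365; arXiv:1111.5160.

\bibitem{RCBM} C. Rosales, A. Ca\~nete, V. Bayle, F. Morgan, \emph{On the isoperimetric problem in Euclidean space with density}, Calc. Var. Partial Differential Equations {\bf 31} (2008), 27--46.

\bibitem{ST} V. N. Sudakov, B. S. Tsirel'son, \emph{Extremal properties of half-spaces for spherically invariant measures}, J. Soviet Math. {\bf 9} (1978), 9--18.

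\end{thebibliography}

\end{document}
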